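\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate,1]{label=\textnormal{(\alph*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{pa}[thm]{}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{assumption}{Assumption}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Af}{\mathbb{A}}
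\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\SU}{SU}

\title{Lusztig Restriction, Wave Front Sets, and Brauer Character Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20C33, 20C20, 20J06}

\begin{document}

\begin{abstract}
Exponential bounds are known for the ordinary characters of a finite reductive group $\bG^F$, but for Brauer characters they have been confined to general and special linear groups. Assuming the defining characteristic $p$ is good, we prove such bounds for every simple module $V$ in every characteristic $\ell\neq p$. We show that $\dim V$ has order of magnitude $q^{d/2}$, where $d$ is the dimension of the wave front set of $V$. The Brauer character at $g$ is $O(q^{\delta/2})$, where $\delta$ is the dimension of the fixed locus of $g$ in this set. The same estimate holds for the number of non-projective Jordan blocks of an element of order $\ell$. All constants depend only on the rank. With no assumption on $p$, we also bound the dimension of $\Ext^j$ between any two simple modules in terms of $j$ and the rank.
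\end{abstract}

\maketitle

\section{Introduction}

\begin{pa}
Let $\bG$ be a connected reductive algebraic group over $\overline{\mathbb F}_p$, and let $F$ be the Frobenius endomorphism attached to an $\mathbb F_q$-structure on $\bG$. Fix a prime $\ell\ne p$ and put $k=\overline{\mathbb F}_\ell$. In this article we study how an element $g\in\bG^F$ acts on a simple $k\bG^F$-module $V$. If $g$ is $\ell$-regular, the problem is to bound the value $\varphi(g)$ of the Brauer character of $V$. If $g$ has order $\ell$, it is to bound the number $j(g,V)$ of Jordan blocks of $g$ of size less than $\ell$. In both cases one is measuring how far $V$ is from being free over $\langle g\rangle$.
\end{pa}

\begin{pa}
For ordinary characters there is a large literature, going back to Gluck \cite{Gl}. Given an $F$-stable Levi subgroup $\bM\leqslant\bG$, let $\alpha_{\bG}(\bM,F)$ be the largest value of $\dim u^{\bM}/\dim u^{\bG}$ for unipotent elements $1\neq u\in\bM^F$, or $0$ if $\bM$ is a torus. Assume $p$ is good and $\bG$ has semisimple rank $r$. For $\chi\in\Irr(\bG^F)$, and elements $g$ whose centraliser lies in $\bM$, Bezrukavnikov--Liebeck--Shalev--Tiep \cite{BLST} proved that
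\[
|\chi(g)|\leqslant f(r)\cdot\chi(1)^{\alpha_{\bG}(\bM,F)}
\]
when $\bM$ is split. Taylor--Tiep \cite{TT} extended this to arbitrary $\bM$, under hypotheses on character sheaves which hold if $Z(\bG)$ is connected. Larsen--Tiep \cite{LT} later obtained an exponential bound at all elements, with a weaker exponent but uniformly in the rank.
\end{pa}

\begin{pa}
Much less is known in characteristic $\ell$. To our knowledge, exponential bounds for Brauer characters have been obtained only for $\GL_n(q)$ and $\SL_n(q)$, see \cite{BLST} and \cite[\S14]{TT}. Brauer characters satisfy no orthogonality relations, so even the centraliser bound is unavailable. One can write $\varphi$ in terms of ordinary characters, but the coefficients are unknown, and $\varphi(1)$ may be far smaller than the degrees involved. For $\ell$-singular elements the character does not determine the Jordan form at all. Here the general results bound eigenspaces by a fixed proportion of $\dim V$, as in \cite{GS}, or bound the degree of the minimal polynomial, as in \cite{TZ}.
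\end{pa}

\begin{pa}
Our main result treats both kinds of element, for all simple modules and all $\ell\neq p$. For $g\in\bG$ we set
\[
\alpha_{\bG}(g)=\max_{\cO}\frac{\dim(\cO\cap C_{\bG}(g))}{\dim\cO},
\]
where $\cO$ runs over the non-trivial unipotent classes of $\bG$ meeting $C_{\bG}(g)$. If there are none then $\alpha_{\bG}(g)=0$.
\end{pa}

\begin{thm}\label{thm:main}
There is a function $f:\mathbb N\to\mathbb N$ with the following property. Let $\bG$ have semisimple rank $r$, let $p$ be good for $\bG$, and let $\ell\neq p$. Let $V$ be a simple $k\bG^F$-module with Brauer character $\varphi$, and let $g\in\bG^F$.
\begin{enumerate}
\item If $g$ is $\ell$-regular then $|\varphi(g)|\leqslant f(r)\cdot\varphi(1)^{\alpha_{\bG}(g)}$.
\item If $g$ is $\ell$-regular, and $\bM$ is an $F$-stable Levi subgroup containing $g$ and $C_{\bG}^\circ(g)$, then $|\varphi(g)|\leqslant f(r)\cdot\varphi(1)^{\alpha_{\bG}(\bM,F)}$.
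\item If $g$ is an $\ell$-element with $g^\ell\in Z(\bG)$ then $j(g,V)\leqslant f(r)\cdot\varphi(1)^{\alpha_{\bG}(g)}$.
\end{enumerate}
\end{thm}

\begin{rem}
If $[\bG,\bG]$ is simple and $g$ is not central then $\alpha_{\bG}(g)<1$, because each non-trivial unipotent class generates $[\bG,\bG]$. If $g$ is regular semisimple then $\alpha_{\bG}(g)=0$. There is no condition on $Z(\bG)$ or on the block of $V$, and $\ell$ may be bad. We do not make $f$ explicit, and the theorem gives no information when $q$ is small compared with $r$.
\end{rem}

\begin{pa}
The proof requires us to find the size of $V$ without knowing the decomposition matrix. In good characteristic, Kawanaka \cite{Kaw} attached a generalised Gelfand--Graev representation $\Gamma_u$ to each unipotent element $u\in\bG^F$, see also \cite[\S5]{Tay}. It is induced from a $p$-subgroup, so it makes sense over $k$. The \emph{wave front set} $\WF(V)$ is the closure of the union of the classes $u^{\bG}$ for which $\Hom_{k\bG^F}(\Gamma_u,V)\ne0$. We do not claim that it is irreducible. For ordinary characters the next result follows from \cite{L92,Tay}. Lower bounds of this kind for $\GL_n(q)$ are due to Brundan--Kleshchev \cite{BK}.
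\end{pa}

\begin{thm}\label{thm:dim}
In the setting of Theorem~\ref{thm:main}, let $d=\dim\WF(V)$. Then
\[
f(r)^{-1}\cdot q^{d/2}\leqslant\dim V\leqslant f(r)\cdot q^{d/2}.
\]
\end{thm}

Parts (a) and (c) of Theorem~\ref{thm:main} together determine the dimensions of the eigenspaces of an arbitrary element, up to a power saving.

\begin{cor}\label{cor:eigen}
In the setting of Theorem~\ref{thm:main}, let $g\in\bG^F$ have order $m>1$ modulo $Z(\bG)$, and let $\alpha$ be the maximum of $\alpha_{\bG}(x)$ over the non-central powers $x$ of $g$. If $\zeta\in k$ is such that $g^m$ acts on $V$ as $\zeta^m$, then
\[
\Bigl|\dim\ker(g-\zeta)-\frac{\dim V}{m}\Bigr|\leqslant 2f(r)\cdot(\dim V)^{\alpha}.
\]
\end{cor}

In type $A$ we obtain the modular form of the bounds for linear and unitary groups in \cite[\S1]{TT}.

\begin{thm}\label{thm:typeA}
Let $G$ be $\GL_n(q)$, $\SL_n(q)$, $\GU_n(q)$ or $\SU_n(q)$, where $n\geqslant3$, and let $\ell\nmid q$. For every irreducible $\ell$-Brauer character $\varphi$ and every non-central $\ell$-regular $g\in G$ we have
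\[
|\varphi(g)|\leqslant f(n-1)\cdot\varphi(1)^{(n-2)/(n-1)}.
\]
Moreover, Corollary~\ref{cor:eigen} holds for $G$ with $\alpha=(n-2)/(n-1)$.
\end{thm}

\begin{pa}
This exponent is best possible for each $\ell$. To see this, take a transvection in $\SL_n(q)$ and the non-trivial composition factor of the permutation module on lines.

Our methods also apply to cohomology. Guralnick--Tiep \cite{GT1} bounded $\dim H^1(G,V)$ in terms of the rank, for groups of Lie type in non-defining characteristic. The problem of higher degrees is discussed in \cite{GT2}. We obtain a bound in all degrees, for all pairs of simple modules.
\end{pa}

\begin{thm}\label{thm:ext}
There is a function $f':\mathbb N\to\mathbb N$ with the following property. If $\bG$ has rank $n$, and $p\neq\ell$ are any primes, then for all simple $k\bG^F$-modules $V,V'$ and all $j\geqslant 0$ we have
\[
\dim\Ext^j_{k\bG^F}(V,V')\leqslant f'(n)^{j+1}.
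\]
\end{thm}

\subsection*{Outline of the Paper}

\begin{pa}
In Section~\ref{sec:proof} we deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:eigen} from Theorem~\ref{thm:dim} and a more precise estimate, Theorem~\ref{thm:local}.

In Section~\ref{sec:mult} we bound the cohomology of the Lusztig restriction of a simple module to a torus. This bounds decomposition numbers in terms of the rank. Such a bound also follows from the tilting representations of Eteve \cite{Et1} and Zhu \cite{Zhu}, and we do not claim it as new. See \cite{Et2,OAI} for related finiteness results. We give a direct proof. It combines the varieties of Bonnaf\'e--Rouquier \cite{BR1,BR2} with Katz's method \cite{Ka2} of bounding Betti numbers by Euler characteristics. For unipotent blocks at good primes $\ell$, bounded decomposition numbers and the unitriangularity theorem of \cite{BDT} allow one to transfer bounds from ordinary characters. We use neither unitriangularity nor basic sets.
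\end{pa}

\begin{pa}
In Sections~\ref{sec:fourier} and~\ref{sec:wf} we expand a Brauer character near a semisimple element in Fourier transforms of nilpotent orbits. We control the expansion by restricting $V$ to $\ell'$-subgroups. This rests on Lusztig's work \cite{L92} and is a finite analogue of \cite{MW}. The estimate for the Fourier transforms follows Katz \cite{Ka1}, and is close in spirit to \cite{Saw}.

In Section~\ref{sec:tate} we treat elements of order $\ell$ by Smith theory. For this use of Tate cohomology see \cite{TV}, and see \cite{Cot} for lower bounds in finite reductive groups. Theorems~\ref{thm:typeA} and~\ref{thm:ext} are proved in Sections~\ref{sec:typeA} and~\ref{sec:ext}.
\end{pa}

\begin{pa}[Notation]
Constants implied by $O(\cdot)$ depend only on an upper bound $r$ for the semisimple rank. We say $q$ is \emph{large} if it exceeds such a constant. We write $W$ for the Weyl group, $|w|$ for the length of $w\in W$, and $\cU(\bG)$ for the unipotent variety. Lusztig induction and restriction are denoted by $R_{\bM}^{\bG}$ and ${}^*R_{\bM}^{\bG}$. We fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$, which we also use to define Brauer characters. In tensor products over a group algebra, left modules are made into right modules by inversion.
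\end{pa}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{pa}
Theorem~\ref{thm:dim} expresses $\varphi(1)$ through the wave front set. The following does the same for the quantities we wish to bound. Part (a) is proved in Section~\ref{sec:wf} and part (b) in Section~\ref{sec:tate}.
\end{pa}

\begin{thm}\label{thm:local}
Assume $p$ is good, and let $V$ be a simple $k\bG^F$-module with Brauer character $\varphi$.
\begin{enumerate}
\item Let $g\in\bG^F$ be $\ell$-regular, with Jordan decomposition $g=su$. Then $\varphi(g)=O(q^{\delta/2})$, where $\delta$ is the maximum of $\dim(\overline{\cC}\cap C_{\bG}(u))$ over the $F$-stable unipotent classes $\cC$ of $C_{\bG}^\circ(s)$ contained in $\WF(V)$.
\item Let $t\in\bG^F$ be an $\ell$-element with $t^\ell\in Z(\bG)$. Then $j(t,V)=O(q^{\delta/2})$, where $\delta=\dim(\WF(V)\cap C_{\bG}(t))$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
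Let $d=\dim\WF(V)$. Theorem~\ref{thm:dim} gives $q^{\alpha d/2}=O(\varphi(1)^\alpha)$ for $0\leqslant\alpha\leqslant1$. So it suffices to show that $\delta\leqslant\alpha d$ for the relevant exponent $\alpha$. As $\WF(V)$ is a finite union of classes of dimension at most $d$, in both parts of Theorem~\ref{thm:local} we have
\[
\delta\leqslant\dim(\WF(V)\cap C_{\bG}(g))\leqslant\alpha_{\bG}(g)\,d.
\]
This proves (a) and (c). In (b) we have $C_{\bG}^\circ(s)\leqslant\bM$, see \cite[\S13]{TT}. Each class $\cC$ in Theorem~\ref{thm:local}(a) therefore contains an element $v\in\bM^F$, and
\[
\dim\cC\leqslant\dim v^{\bM}\leqslant\alpha_{\bG}(\bM,F)\dim v^{\bG}\leqslant\alpha_{\bG}(\bM,F)\,d.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eigen}]
Let $g'$ and $g''$ be the $\ell'$-part and the $\ell$-part of $g$. Write $m=m'\ell^a$ with $\ell\nmid m'$. Central $\ell$-elements act trivially on $V$, so $g'^{\,m'}$ acts as $\zeta^{m'}$. If $\tilde\zeta$ is the Brauer lift of $\zeta$, the $\zeta$-eigenspace $V_\zeta$ of $g'$ has dimension
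\[
\frac1{m'}\sum_{i=0}^{m'-1}\tilde\zeta^{-i}\varphi(g'^{\,i}).
\]
By Theorem~\ref{thm:main}(a), this differs from $\dim V/m'$ by at most $f(r)(\dim V)^\alpha$. This finishes the proof if $a=0$, so assume $a>0$.

The dimension of $\ker(g-\zeta)$ is the number of Jordan blocks of $g''$ on $V_\zeta$. It differs from $\dim V_\zeta/\ell^a$ by at most the number of blocks of size less than $\ell^a$. Let $t$ be the $\ell^{a-1}$-th power of $g''$. On each such block, $t$ has a Jordan block of size less than $\ell$. So the number of such blocks is at most $j(t,V)$, and we apply Theorem~\ref{thm:main}(c).
\end{proof}

\section{Bounding the Multiplicities}\label{sec:mult}

\begin{pa}
In this section $p$ is arbitrary and $q$ is large. Let $Z$ be a quasi-projective $\bG^F$-variety whose point stabilisers are $p$-groups. Then $\RG_c(Z)=\RG_c(Z,k)$ is a perfect complex of $k\bG^F$-modules, see \cite[\S3]{DL} and \cite[\S3]{BR1}. For a finite dimensional $k\bG^F$-module $V$ we set
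\[
h^i(Z,V)=\dim H^i\bigl(\RG_c(Z)\otimes^{L}_{k\bG^F}V\bigr),\qquad b(Z,V)=\sum_ih^i(Z,V).
\]
These are the compactly supported Betti numbers of the sheaf $\mathcal V$ on $\bG^F\backslash Z$ defined by $V$. In particular, $b$ is subadditive for partitions into an open and a closed subset. It is unchanged on passing to an equivariant bundle of affine spaces.
\end{pa}

\begin{lem}\label{lem:torus}
Let $\pi:Z\to\Gm^a$ be a $\bG^F$-invariant morphism. Assume a torus $\bS$ acts on $Z$, commuting with $\bG^F$, and that $\pi$ is equivariant for a surjective homomorphism $\bS\to\Gm^a$. Then $b(Z,V)\leqslant2^a\,b(\pi^{-1}(1),V)$.
\end{lem}

\begin{proof}
The sheaves $R^i\pi_!\mathcal V$ are $\bS$-equivariant, so they are iterated extensions of Kummer local systems of rank one. Their total rank is $b(\pi^{-1}(1),V)$. The Betti numbers of a Kummer local system on $\Gm^a$ have sum at most $2^a$.
\end{proof}

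\begin{pa}\label{pa:varieties}
Until Lemma~\ref{lem:words} inclusive we assume $[\bG,\bG]$ is simply connected. Let $\bB=\bT\bU$ be an $F$-stable Borel subgroup, with $\bT$ an $F$-stable maximal torus. A simple reflection $s$, with coroot $\alpha^\vee$, determines a subgroup $\bG_s\cong\SL_2$. The lower left entry gives a smooth $\bU$-biinvariant map $\bG_s\bU\to\Af^1$. Its fibre over $0$ is $\alpha^\vee(\Gm)\bU$. Its fibre over $1$ is $\bU\dot s\bU$, where $\dot s$ is the Tits representative of $s$.

Let $\bw=(s_1,\dots,s_m)$ be a word in the simple reflections, with coroots $\alpha_i^\vee$. Following \cite{BR1,BR2}, we put
\begin{align*}
\widetilde X&=\{(x_0\bU,\dots,x_m\bU)\mid x_{i-1}^{-1}x_i\in\bG_{s_i}\bU,\ x_m\bU=F(x_0)\bU\},\\
\bS&=\{(t_0,\dots,t_m)\in\bT^{m+1}\mid t_{i-1}^{-1}t_i\in\alpha_i^\vee(\Gm),\ t_m=F(t_0)\}.
\end{align*}
By Lang's theorem, $\widetilde X$ is an $\bS$-torsor over the usual projective compactification $\overline X\subseteq(\bG/\bB)^{m+1}$ of the Deligne--Lusztig variety $X(\bw)$.

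The lower left entries of the $x_{i-1}^{-1}x_i$ define a $\bG^F$-invariant map $c:\widetilde X\to\Af^m$. This map is smooth. Indeed, for $m\geqslant1$ the variety of tuples $(x,y_1,\dots,y_m)\in\bG\times\prod\bG_{s_i}\bU$ with $x^{-1}F(x)=y_1\cdots y_m$ is a $\bU^m$-torsor over $\widetilde X$, and it is \'etale over $\prod\bG_{s_i}\bU$.
\end{pa}

\begin{pa}\label{pa:strata}
Define characters $\epsilon_i$ and $\epsilon_i'$ of $\bS$ by
\[
\alpha_i^\vee(\epsilon_i(t))=s_i(t_{i-1})^{-1}t_i,\qquad\alpha_i^\vee(\epsilon'_i(t))=t_{i-1}^{-1}t_i.
\]
By Lang's theorem, choosing one of $\epsilon_i,\epsilon_i'$ for each $i$ gives a surjection $\bS\to\Gm^m$ with finite kernel. The map $c$ is equivariant when $\bS$ acts on $\Af^m$ through $(\epsilon_1,\dots,\epsilon_m)$.

For $I\subseteq\{1,\dots,m\}$, let $a_I\in\Af^m$ have coordinates $0$ in $I$ and $1$ elsewhere. Denote its $\bS$-orbit by $\Omega_I$ and its stabiliser by $\bS_I$, and set $Y_I=c^{-1}(a_I)$. Let $\bw_I$ be the word obtained by deleting the letters indexed by $I$. The variety $\overline X$ is stratified by the $X(\bw_I)$, and the projection $\rho_I:Y_I\to X(\bw_I)$ is an $\bS_I$-torsor. In particular, $Y(\bw):=Y_\emptyset$ is the usual Deligne--Lusztig covering of $X(\bw)$, with finite abelian group $T_{\bw}:=\bS_\emptyset$. If $\bw$ is a reduced expression of $w\in W$ we write $X(w)$, $Y(w)$ and $T_w$.
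\end{pa}

\begin{lem}\label{lem:boundary}
In the derived category of $k\bG^F$, the cone of $\RG_c(Y(\bw))\to\RG(Y(\bw))$ is an iterated extension of shifts of the complexes $\RG_c(Y_I)$, one for each $I\neq\emptyset$. Moreover, $b(Y_I,V)\leqslant2^{|I|}\,b(Y(\bw_I),V)$.
\end{lem}

\begin{proof}
All functors are derived. Let $\rho:Y(\bw)\to\overline X$ be the projection. As $\overline X$ is proper, the cone is an iterated extension of the complexes $\RG_c(X(\bw_I),\rho_*k)$ with $I\ne\emptyset$. So we need $\bG^F$-equivariant isomorphisms
\[
(\rho_*k)|_{X(\bw_I)}\cong\rho_{I!}k[|I|].
\]
The map $c$ induces a smooth $\bG^F$-invariant morphism $\bar c:\overline X\to[\Af^m/\bS]$. The maps $\rho$ and $\rho_I$ are the base changes of the points $a_\emptyset$ and $a_I$. Let $o:\bS\to\Af^m$ and $o_I:\bS\to\Omega_I$ be the orbit maps of these points. By smooth and proper base change, it suffices to find an $\bS$-equivariant isomorphism $(o_*k)|_{\Omega_I}\cong o_{I!}k[|I|]$.

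Consider the open set $\Af^I\times\Omega_I$ of $\Af^m$, with its projection $\mathrm{pr}$ to $\Omega_I$. Some cocharacter of $\bS$ contracts this set onto $\Omega_I$. The contraction lemma then gives $(o_*k)|_{\Omega_I}\cong\mathrm{pr}_*o_*k=o_{I*}k$. The map $o_I$ is a torsor under the $|I|$-dimensional torus $\bS_I^\circ$, followed by a finite map. For a $\Gm$-torsor $\tau$, both $\tau_*k$ and $\tau_!k[1]$ are cones of the first Chern class $k[-2]\to k$. The K\"unneth formula now gives $o_{I*}k\cong o_{I!}k[|I|]$.

For the last assertion, note that on $Y_I$ we have $x_{i-1}^{-1}x_i\in\alpha_i^\vee(z_i)\bU$ for $i\in I$. The map $(z_i)_{i\in I}:Y_I\to\Gm^I$ has fibre $Y(\bw_I)$ over $1$. It is equivariant for the surjection $(\epsilon_i')_{i\in I}:\bS_I^\circ\to\Gm^I$, so Lemma~\ref{lem:torus} applies.
\end{proof}

\begin{lem}\label{lem:words}
If $\bw$ has $m$ letters then $b(Y(\bw),V)\leqslant3^m\max_{|v|\leqslant m}b(Y(v),V)$, where $v$ runs over $W$.
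\end{lem}

\begin{proof}
We may assume $\bw$ is not reduced. Braid moves do not change $Y(\bw)$, so we may assume $s_i=s_{i+1}$ for some $i$. Let $\bw'$ and $\bw''$ be obtained by deleting one, respectively both, of these letters. We forget the coordinate $x_i\bU$ and calculate in $\SL_2$.

The closed subset on which $x_{i-1}\bB=x_{i+1}\bB$ is an $\Af^1$-bundle over a variety isomorphic to $Y(\bw'')$. Its complement is isomorphic to the subset of the variety $\widetilde X$ for $\bw'$ on which $c_i\ne0$ and all other coordinates of $c$ equal $1$. This subset is a torsor over $X(\bw')$ under the group $\bS'=\bigcap_{j\ne i}\ker\epsilon_j$, formed for $\bw'$. Applying Lemma~\ref{lem:torus} to $c_i$, we get
\[
b(Y(\bw),V)\leqslant b(Y(\bw''),V)+2\,b(Y(\bw'),V).
\]
The result follows by induction.
\end{proof}

We now allow $\bG$ to be any connected reductive group.

\begin{prop}\label{prop:offmiddle}
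Let $w\in W$ have length $m$. Then $h^i(Y(w),V)=0$ for $i<m$, and
\[
\sum_{i>m}h^i(Y(w),V)\leqslant5^m\sum_{|v|<m}b(Y(v),V).
\]
\end{prop}

\begin{proof}
There is an $F$-equivariant surjection $\bG'\to\bG$ whose kernel is a central torus $\mathbf Z$, with $[\bG',\bG']$ simply connected, see \cite[\S10]{TT}. The variety $Y(w)$ for $\bG$ is the quotient of that for $\bG'$ by the free action of $\mathbf Z^F$. So inflating $V$ preserves the numbers $h^i$, and we may assume $\bG=\bG'$.

As $q$ is large, $Y(w)$ is affine \cite[9.7]{DL}. It is also smooth of dimension $m$, so $H^i_c(Y(w))=0$ for $i<m$. As $k\bG^F$ is self-injective, $\RG_c(Y(w))$ is represented by a complex of projective modules in degrees $m,\dots,2m$. By duality, $\RG(Y(w))$ is represented by one in degrees $0,\dots,m$. This gives the vanishing. Together with Lemma~\ref{lem:boundary} it shows that
\[
\sum_{i>m}h^i(Y(w),V)\leqslant\sum_{I\ne\emptyset}2^{|I|}\,b(Y(\bw_I),V),
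\]
where $\bw$ is a reduced expression of $w$. Now apply Lemma~\ref{lem:words}.
\end{proof}

\begin{thm}\label{thm:betti}
For $\chi\in\Irr(\bG^F)$ let $d_{\chi,V}$ be the decomposition numbers. Then for every $w\in W$ we have
\[
B_w:=\sum_{V\text{ simple}}d_{\chi,V}\,b(Y(w),V)=O(1).
\]
\end{thm}

\begin{proof}
Put $e_w(V)=\sum_i(-1)^ih^i(Y(w),V)$ and $m=|w|$. Proposition~\ref{prop:offmiddle} gives
\[
b(Y(w),V)\leqslant(-1)^me_w(V)+2\cdot5^m\sum_{|v|<m}b(Y(v),V).
\]
The perfect complex $\RG_c(Y(w))$ lifts to characteristic zero. Its character there is the sum $\sum_\theta R_w(\theta)$ of the Deligne--Lusztig characters attached to $w$. Hence
\[
\sum_Vd_{\chi,V}\,e_w(V)=\sum_\theta\langle R_w(\theta),\overline\chi\rangle.
\]
By \cite[6.3, 6.8]{DL}, at most $|W|$ terms on the right are non-zero, and each has absolute value at most $|W|$. So $B_w\leqslant|W|^2+2\cdot5^m\sum_{|v|<m}B_v$, and we conclude by induction on $m$.
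\end{proof}

\begin{cor}\label{cor:mult}
The following hold.
\begin{enumerate}
\item If $V$ is simple then $b(Y(w),V)=O(1)$ for all $w$, and $b(Y(w),V)\ne0$ for some $w$.
\item The reduction modulo $\ell$ of any $\chi\in\Irr(\bG^F)$ has length $O(1)$.
\item Each irreducible Brauer character is the restriction of a class function $\sum_\chi a_\chi\chi$ with $\sum_\chi|a_\chi|=O(1)$.
\end{enumerate}
\end{cor}

\begin{proof}
The regular character is a linear combination of the functions $\sum_\theta R_w(\theta)$, see \cite[7.5]{DL}. So $\dim V$ is a linear combination of the $e_w(V)$, one of which must be non-zero. Parts (a) and (b) now follow from Theorem~\ref{thm:betti}.

Let $\Phi$ be the character of a projective indecomposable module. As $\Phi(1)\ne0$, we have $\langle\Phi,R_w(\theta)\rangle\neq0$ for some $w$ and $\theta$. As $\Phi$ vanishes on $\ell$-singular elements, we may replace $\theta$ by its $\ell'$-part. So every simple module occurs in the reduction of a character in the Lusztig series of an $\ell'$-element. By \cite{BrM}, this series is determined by the block of the module. A Lusztig series has at most $|W|^2$ elements, so by (b) each block has $O(1)$ simple modules.

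The decomposition matrix of a block thus has $O(1)$ columns. These are linearly independent, and their entries are integers of size $O(1)$. Cramer's rule for an invertible square submatrix gives (c).
\end{proof}

\begin{cor}\label{cor:pim}
Let $\nu$ be an $\mathbb N$-valued function on isomorphism classes of perfect complexes of $k\bG^F$-modules. Assume it is additive on direct sums, invariant under shifts, and subadditive on distinguished triangles. Then
\[
\sum_P\nu(P)=O\Bigl(\max_{w\in W}\nu\bigl(\RG_c(Y(w))\bigr)\Bigr),
\]
where $P$ runs over the projective indecomposable modules.
\end{cor}

\begin{proof}
Let $C_w$ be the minimal complex of projective modules representing $\RG_c(Y(w))$. For simple $V$, the multiplicity of the projective cover of $V^*$ in $C_w^i$ is $h^i(Y(w),V)$, which is $O(1)$. By Corollary~\ref{cor:mult}(a), every $P$ occurs in some $C_w$.

Let $\Sigma_m$ be the sum of $\nu(P)$ over those $P$ occurring in some $C_v$ with $|v|\leqslant m$. Suppose $|w|=m$. By Proposition~\ref{prop:offmiddle}, every summand of $C_w^i$ with $i\neq m$ is counted in $\Sigma_{m-1}$. Hence
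\[
\nu(C_w^m)\leqslant\nu(C_w)+\sum_{i>m}\nu(C_w^i)\leqslant\nu(C_w)+O(\Sigma_{m-1}).
\]
As $\Sigma_m\leqslant\Sigma_{m-1}+\sum_{|w|=m}\nu(C_w^m)$, the result follows by induction on $m$.
\end{proof}

\section{Fourier Transforms of Nilpotent Orbits}\label{sec:fourier}

\begin{pa}
We begin with some reductions. Theorems~\ref{thm:dim} and~\ref{thm:local} are trivial if $q=O(1)$, because then $\dim V\leqslant|\bG^F:Z(\bG)^F|^{1/2}=O(1)$.

To prove them we may replace $\bG$ by $\bG'$ if there is an $F$-equivariant surjection $\bG'\to\bG$ whose kernel is a central torus. We may also apply a bijective central isogeny in either direction. Indeed, simple modules inflate, and $\ell$-elements and $\ell$-regular elements lift. The unipotent varieties are identified, as are the data defining the $\Gamma_u$. Finally, a unipotent element which commutes with $g$ modulo the centre commutes with $g$.

We may thus assume $[\bG,\bG]$ is simply connected. We may then assume $\bG=(Z^\circ(\bG)\times[\bG,\bG])/A$, with $A$ finite of order prime to $p$. In this quotient we replace each factor $\SL_n$ by $(\SL_n\times\Gm)/\mu_{p^a}$, where $p^a$ is the $p$-part of $n$. On points this only adds a direct factor which is a torus. This justifies the following.
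\end{pa}

\begin{assumption}
In Sections~\ref{sec:fourier}--\ref{sec:tate} we assume that $p$ is good, $q$ is large, and $[\bG,\bG]$ is simply connected. We also assume that $\bG$ is linked by separable central isogenies to a direct product of a torus, general linear groups, and simple groups not of type $A$.
\end{assumption}

\begin{pa}
Let $\fg=\Lie\bG$. We fix a non-degenerate invariant symmetric form $\kappa$ on $\fg$, and a Springer isomorphism $\log$ from $\cU(\bG)$ to the nilpotent cone. Both are defined over $\mathbb F_q$ and chosen as in \cite[\S\S4--5]{Tay}. We use $\log$ to identify unipotent classes with nilpotent orbits. We also fix a non-trivial character $\psi$ of $(\mathbb F_q,+)$.

Let $\bH$ be the centraliser of a semisimple element of $\bG^F$, possibly $\bG$ itself. It is connected, and $\kappa$ and $\log$ restrict to data of the same kind for $\bH$ and $\fh=\Lie\bH$. The prime $p$ is acceptable for $\bH$ in the sense of \cite[6.1]{Tay}. Indeed, $\bH$ is a Levi subgroup of the centraliser of an isolated element. In a simple group not of type $A$, a good prime is very good for the centraliser of any isolated element.
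\end{pa}

\begin{pa}
Let $\iota=(\cO_\iota,\mathcal E_\iota)$ run over the $F$-stable pairs consisting of a nilpotent orbit in $\fh$ and an irreducible equivariant $\overline{\mathbb Q}_\ell$-local system on it. Put $d_\iota=\dim\cO_\iota$, and give $\mathcal E_\iota$ a Weil structure of finite order. Let $X_\iota$ be the characteristic function of $\mathrm{IC}(\overline{\cO}_\iota,\mathcal E_\iota)$. The perverse sheaf $K_\iota=\mathrm{IC}(\overline{\cO}_\iota,\mathcal E_\iota)[d_\iota]$ is pure of weight $d_\iota$. We define a unipotently supported class function on $\bH^F$ by
\[
\Theta_\iota(u)=q^{-d_\iota/2}\sum_{\eta\in\fh^F}X_\iota(\eta)\,\psi(\kappa(\eta,\log u)),\qquad u\in\cU(\bH)^F.
\]
We need the following known facts.
\end{pa}

\begin{thm}[Lusztig]\label{thm:lusztig}
Under our assumptions the following hold.
\begin{enumerate}
\item There are $O(1)$ pairs $\iota$. At any nilpotent element, the stalks of $K_\iota$ and of its Fourier--Deligne transform have total dimension $O(1)$.
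\item The $\Theta_\iota$ form a basis of the unipotently supported class functions on $\bH^F$. This space also has an orthogonal basis of generalised Green functions $Q=R_{\bL}^{\bH}(\gamma)$. Here $\bL$ is an $F$-stable Levi subgroup, $\gamma$ is unipotently supported, and
\[
\langle\gamma,\gamma\rangle_{\bL^F}=|Z^\circ(\bL)^F|^{-1}\leqslant\langle Q,Q\rangle_{\bH^F}.
\]
Each $Q$ is a linear combination of the $\Theta_\iota$ with coefficients $O(1)$.
\end{enumerate}
\end{thm}

\begin{pa}
We explain how to read this from the literature. The generalised Springer correspondence attaches to $\iota$ a Levi subgroup $\bL$ and a character $E$ of $N_{\bH}(\bL)/\bL$. Let $\hat\iota$ be the pair in the same series attached to $E\otimes\mathrm{sgn}$. On the nilpotent cone, the Fourier--Deligne transform of $K_\iota$ is a shift of $K_{\hat\iota}$. Up to a scalar of absolute value $1$ we have
\[
\Theta_\iota=q^{(\dim\bH-d_{\hat\iota}-\dim Z(\bL))/2}\,X_{\hat\iota}\circ\log.
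\]
This is proved in \cite{L92} for large $p$, and in \cite{Let,Tay} for acceptable $p$.

The stalk dimensions of the $K_\iota$ are computed by the algorithm of \cite[\S24]{L86}, whose input has $O(1)$ possible values. The generalised Green functions are obtained from the right hand sides above through the character tables of the cosets $(N_{\bH}(\bL)/\bL).F$. For large $q$ they are Lusztig induced from cuspidal functions \cite{L90}. Their orthogonality relations are given in \cite[\S3]{DLM}.
\end{pa}

\begin{prop}\label{prop:phase}
For $u\in\cU(\bH)^F$ we have $\Theta_\iota(u)=O(q^{\delta/2})$, where $\delta=\dim(\overline{\cO}_\iota\cap C_{\bG}(u))$.
\end{prop}

\begin{proof}
Put $x=\log u$, $K=K_\iota$ and $Z=\{\eta\in\overline{\cO}_\iota\mid[\eta,x]=0\}$. Nilpotent orbits of $\bG$ are separable \cite[\S2]{Jan}, so $Z\subseteq\Lie C_{\bG}(x)=\Lie C_{\bG}(u)$. Hence $u$ fixes $Z$ pointwise, and $\dim Z\leqslant\delta$.

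Let $N$ be the direct image with compact supports of $K$ under $\kappa(-,x):\fh\to\Af^1$. Let $\cL_\psi$ be the Artin--Schreier sheaf. The groups $H^i_c(\Af^1,N\otimes\cL_\psi)$ have total dimension $O(1)$ by Theorem~\ref{thm:lusztig}(a). By Deligne's theorem they have weights at most $d_\iota+i$. By the trace formula it suffices to show that they vanish for $i>\delta$. This is clear if $x=0$, so assume $x\ne0$.

Let $\mathbb P$ be the projective completion of $\fh$, and let $K'$ be the extension of $K$ by zero to $\mathbb P$. Consider the proper map
\[
\pi:E=\{([\eta:z],a)\in\mathbb P\times\Af^1\mid\kappa(\eta,x)=az\}\longrightarrow\Af^1.
\]
The pull-back $K''$ of $K'$ to $E$ is the extension of $K$ by zero from the affine open subset $z\neq0$. So $K''$ is perverse and $N=\pi_*K''$. Let $\Phi$ be the perverse sheaf of vanishing cycles of $K''$ at $a=0$.

We claim that $\Phi$ vanishes at $[\eta:z]$ whenever $[\eta,x]\ne0$. The action of $\bH$ identifies $\bH\times E$ with
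\[
E'=\{(h,[\eta:z],a)\mid\kappa(\Ad(h)\eta,x)=az\}.
\]
By equivariance, it identifies the pull-back of $K''$ with the pull-back of $K'$ under $(h,[\eta:z],a)\mapsto[\eta:z]$. The projection $E'\to\mathbb P\times\Af^1$ is smooth at $(1,[\eta:z],0)$, because the linear form $y\mapsto\kappa([y,\eta],x)=\kappa(y,[\eta,x])$ is non-zero. A complex on $\mathbb P\times\Af^1$ pulled back from $\mathbb P$ has no vanishing cycles, and vanishing cycles commute with smooth pull-back. This proves the claim.

Thus $\Phi$ is supported on the closure of the cone $Z$ in $\mathbb P$. Its hypercohomology therefore vanishes in degrees greater than $\delta$. By proper base change, ${}^pH^i(N)$ has no vanishing cycles at $0$ when $i>\delta$.

Finally, $K$ is equivariant for scaling by squares, because the stabilisers of a nilpotent element in $\bH$ and in $\bH\times\Gm$ have the same component group. So each composition factor of ${}^pH^i(N)$ is constant, or supported at $0$, or the extension by zero of a non-trivial Kummer sheaf. The last two kinds have non-zero vanishing cycles at $0$, so only constant factors occur when $i>\delta$. The functor $\RG_c(\Af^1,-\otimes\cL_\psi)$ kills the constant factors and places the others in degree $0$. This gives the required vanishing.
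\end{proof}

\begin{pa}\label{pa:whittaker}
Let $\lambda$ be a cocharacter of $\bH$ defined over $\mathbb F_q$, with grading $\fh=\bigoplus\fh_i$. For $i\geqslant1$ let $\bU_i\leqslant\bH$ be the unipotent subgroup generated by the root subgroups of weight at least $i$. By equivariance under $\lambda$, the map $\log$ sends $\bU_2$ isomorphically onto $\fh_{\geqslant2}$, and its component in $\fh_2$ is a homomorphism. For $\xi\in\fh_{-2}^F$ we thus get a linear character $\psi_\xi(u)=\psi(\kappa(\xi,\log u))$ of $\bU_2^F$. We call $(\lambda,\xi)$ a \emph{Whittaker pair}. For a class function $\vartheta$ on $\bH^F$ we set
\[
m_{\lambda,\xi}(\vartheta)=\langle\vartheta,\psi_\xi\rangle_{\bU_2^F}.
\]

We call the pair \emph{neutral} if $\lambda^{-1}$ is a cocharacter associated to $\xi$. Every nilpotent $\xi\in\fh^F$ lies in a neutral pair. For a neutral pair we have
\begin{equation}\label{eq:neutral}
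C_{\bH}(\xi)\cap\bU_1=1,\qquad\fh_{\leqslant-2}\subseteq[\fh,\xi],\qquad\dim\Ad(\bH)\xi=\dim\fh_{\geqslant1}+\dim\fh_{\geqslant2},
\end{equation}
see \cite{Pre}, \cite[\S5]{Jan} and \cite[\S3]{Tay}. In this case the character of $\bH^F$ induced from $\psi_\xi$ is $q^{\dim\fh_1/2}$ times a generalised Gelfand--Graev character attached to the geometric orbit of $\xi$. All generalised Gelfand--Graev characters arise in this way \cite[\S5]{Tay}.
\end{pa}

\begin{lem}\label{lem:triangular}
Let $(\lambda,\xi)$ be a Whittaker pair. Then $m_{\lambda,\xi}(\Theta_\iota)=0$ unless $\xi\in\overline{\cO}_\iota$. If the pair is neutral and $\xi\in\cO_\iota$, then $m_{\lambda,\xi}(\Theta_\iota)=q^{\dim\fh_1/2}X_\iota(\xi)$.
\end{lem}

\begin{proof}
The orthogonal complement of $\fh_{\geqslant2}$ is $\fh_{\geqslant-1}$. Putting $\Sigma=\xi+\fh_{\geqslant-1}$, we get
\[
m_{\lambda,\xi}(\Theta_\iota)=q^{-d_\iota/2}\sum_{\eta\in\Sigma^F}X_\iota(\eta).
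\]
The action $z\mapsto z^2\Ad\lambda(z)$ of $\Gm$ preserves nilpotent orbits and contracts $\Sigma$ to $\xi$. This gives the first assertion.

In the second case, \eqref{eq:neutral} shows that $\Sigma$ meets $\cO_\iota$ transversally at $\xi$. By the contraction, $\Sigma\cap\cO_\iota$ is irreducible, of dimension $\dim\fh_{\geqslant1}$. It contains the closed orbit $\Ad(\bU_1)\xi$, which has trivial stabiliser and hence the same dimension. So the two are equal. The sum therefore has $q^{\dim\fh_{\geqslant1}}$ terms in $\cO_\iota$, all equal to $X_\iota(\xi)$. By the contraction, $\Sigma$ meets no other orbit in $\overline{\cO}_\iota$.
\end{proof}

\begin{pa}
If $\vartheta=\sum c_\iota\Theta_\iota$, we let $\supp(\vartheta)$ be the union of the $\overline{\cO}_\iota$ with $c_\iota\ne0$. For a fixed orbit $\cO$, the restrictions to $\cO^F$ of the $X_\iota$ with $\cO_\iota=\cO$ are linearly independent. Lemma~\ref{lem:triangular} therefore has the following consequence.
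\end{pa}

\begin{cor}\label{cor:support}
If $m_{\lambda,\xi}(\vartheta)\ne0$ for a Whittaker pair then $\xi\in\supp(\vartheta)$. Moreover, $\supp(\vartheta)$ is the closure of the union of the orbits of those $\xi$ for which $m_{\lambda,\xi}(\vartheta)\ne0$ for some neutral pair $(\lambda,\xi)$.
\end{cor}

\section{Wave Front Sets of Simple Modules}\label{sec:wf}

\begin{pa}
Let $s\in\bG^F$ be semisimple and let $\bH=C_{\bG}(s)$. For a class function $\chi$ on $\bG^F$, let $d^s\chi$ be the unipotently supported class function $u\mapsto\chi(su)$ on $\bH^F$. If $s$ is $\ell$-regular, this also makes sense for Brauer characters. Throughout this section $V$ is a simple $k\bG^F$-module with Brauer character $\varphi$.
\end{pa}

\begin{prop}\label{prop:expansion}
If $s$ is $\ell$-regular then $d^s\varphi=\sum_\iota c_\iota\Theta_\iota$ with $c_\iota=O(1)$.
\end{prop}

\begin{proof}
By Corollary~\ref{cor:mult}(c) we may replace $\varphi$ by some $\chi\in\Irr(\bG^F)$. Let $Q=R_{\bL}^{\bH}(\gamma)$ be as in Theorem~\ref{thm:lusztig}(b), and put $Z=Z^\circ(\bL)^F$. It suffices to show that $\langle d^s\chi,Q\rangle=O(|Z|^{-1})$.

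The Levi subgroup $\bM=C_{\bG}(Z^\circ(\bL))$ contains $s$, and $C_{\bM}(s)=\bL$. By the character formula for Lusztig restriction \cite[Ch.~12]{DM},
\[
\langle d^s\chi,Q\rangle_{\bH^F}=\langle d^s({}^*R_{\bM}^{\bG}\chi),\gamma\rangle_{\bL^F}.
\]
The Mackey formula \cite{BoM} writes ${}^*R_{\bM}^{\bG}\circ R_{\bM}^{\bG}$ as a sum of at most $|W|$ composites of Lusztig restrictions and inductions inside $\bM$ and its conjugates. By induction on the semisimple rank, $R_{\bM}^{\bG}$ has operator norm $O(1)$. Thus the virtual character ${}^*R_{\bM}^{\bG}\chi$ is a signed sum of $O(1)$ irreducible characters $\eta$ of $\bM^F$.

Split the sum $\langle\eta,\eta\rangle=1$ according to the class of the semisimple part. For each $z\in Z$ the class of $zs$ contributes $\langle d^s\eta,d^s\eta\rangle_{\bL^F}$, because $z$ is central in $\bM$. The elements $zs$ lie in a common maximal torus, so they represent at least $|Z|/|W|$ classes. Hence $\langle d^s\eta,d^s\eta\rangle_{\bL^F}\leqslant|W|/|Z|$. As $\langle\gamma,\gamma\rangle=|Z|^{-1}$, the Cauchy--Schwarz inequality completes the proof.
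\end{proof}

\begin{pa}\label{pa:wf-supp}
Let $(\lambda,\xi)$ be a Whittaker pair for $\bG$. As $\bU_2^F$ is an $\ell'$-group, $m_{\lambda,\xi}(\varphi)$ is the dimension of the $\psi_\xi$-eigenspace $V_{\lambda,\xi}$ of $\bU_2^F$ on $V$. Corollary~\ref{cor:support} therefore shows that
\begin{equation}\label{eq:wf}
\WF(V)=\supp(d^1\varphi),\qquad\text{and}\qquad V_{\lambda,\xi}\ne0\ \Longrightarrow\ \xi\in\WF(V).
\end{equation}
\end{pa}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
Write $d^1\varphi=\sum c_\iota\Theta_\iota$ as in Proposition~\ref{prop:expansion}, so that
\[
\dim V=\sum_\iota c_\iota\,q^{-d_\iota/2}\sum_{\eta\in\fg^F}X_\iota(\eta).
\]
An orbit of dimension $d'$ in $\overline{\cO}_\iota$ has $O(q^{d'})$ rational points. On this orbit $X_\iota=O(q^{(d_\iota-d')/2})$, because $K_\iota$ is perverse and pure. So its contribution is $O(q^{d'/2})$. Orbits have even dimension, so by \eqref{eq:wf} we get
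\[
\dim V=q^{-d/2}\sum_\xi n_\xi+O(q^{d/2-1}),\qquad n_\xi=\sum_{\iota\,:\,\xi\in\cO_\iota}c_\iota X_\iota(\xi).
\]
Here $\xi$ runs over the rational points of the $d$-dimensional orbits in $\WF(V)$.

We have $n_\xi=O(1)$, which gives the upper bound. By Lemma~\ref{lem:triangular}, $n_\xi$ is the multiplicity $\dim\Hom_{k\bG^F}(\Gamma,V)$ of the generalised Gelfand--Graev representation $\Gamma$ defined by $\xi$. So each $n_\xi$ is a non-negative integer. By the definition of $\WF(V)$, it is positive on at least one $\bG^F$-orbit. The size of this orbit is at least a positive constant, depending only on $r$, times $q^d$. As $q$ is large, the lower bound follows.
\end{proof}

\begin{rem}\label{rem:H}
The case $s=1$ of Proposition~\ref{prop:expansion}, and the proof just given, use only the Mackey formula and the results of Sections~\ref{sec:mult} and~\ref{sec:fourier}. They apply without change to the simple modules of $\bH^F$.
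\end{rem}

\begin{lem}\label{lem:descent}
If $s$ is $\ell$-regular then $\supp(d^s\varphi)\subseteq\WF(V)$.
\end{lem}

\begin{proof}
Let $(\lambda,\xi)$ be a Whittaker pair for $\bH$ with $m_{\lambda,\xi}(d^s\varphi)\neq0$. It is also a Whittaker pair for $\bG$. Let $P\leqslant\bG^F$ and $P_0\leqslant\bH^F$ be the corresponding groups $\bU_2^F$. The element $s$ normalises $P$ and fixes $\psi_\xi$, and $P_0=C_P(s)$.

As $s$ has order prime to $p$, each element of $sP$ can be written as $a(sy)a^{-1}$, with $a\in P$ and $y\in P_0$, in exactly $|P_0|$ ways. The function $sx\mapsto\psi_\xi(x)$ is invariant under conjugation by $P$. Hence
\[
m_{\lambda,\xi}(d^s\varphi)=\frac1{|P_0|}\sum_{y\in P_0}\varphi(sy)\overline{\psi_\xi(y)}=\frac1{|P|}\sum_{x\in P}\varphi(sx)\overline{\psi_\xi(x)}.
\]
As $P\langle s\rangle$ is an $\ell'$-group, the right hand side is the value at $s$ of the Brauer character of $V_{\lambda,\xi}$. So $V_{\lambda,\xi}\ne0$, and $\xi\in\WF(V)$ by \eqref{eq:wf}. Now apply Corollary~\ref{cor:support} to $\bH$.
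\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}(a)]
By Proposition~\ref{prop:expansion} we have $\varphi(su)=\sum c_\iota\Theta_\iota(u)$, with $O(1)$ terms and $c_\iota=O(1)$. By Lemma~\ref{lem:descent}, only $F$-stable orbits $\cO_\iota\subseteq\WF(V)$ occur. We conclude by Proposition~\ref{prop:phase}.
\end{proof}

\section{Elements of Order $\ell$}\label{sec:tate}

\begin{pa}
Let $t\in\bG^F$ be an $\ell$-element with $t^\ell\in Z(\bG)$, and put $\bH=C_{\bG}(t)$. Let $V$ be a simple $k\bG^F$-module, so that $t^\ell$ acts trivially on $V$. Let $\langle\sigma\rangle$ be a cyclic group of order $\ell$, acting on $\bG$ as conjugation by $t$ and on $V$ as $t$. We write $\widehat H^i$ for the Tate cohomology of $\langle\sigma\rangle$. The $k\bH^F$-module
\[
\widehat H^0(V)=V^t/(1+t+\dots+t^{\ell-1})V
\]
has dimension $j(t,V)$. We bound first the size and then the number of its composition factors.
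\end{pa}

\begin{lem}\label{lem:tate-wf}
If $S$ is a composition factor of $\widehat H^0(V)$ then $\WF(S)\subseteq\WF(V)\cap\bH$.
\end{lem}

\begin{proof}
Let $(\lambda,\xi)$ be a Whittaker pair for $\bH$ with $S_{\lambda,\xi}\neq0$. Define $P$ and $P_0=C_P(t)$ as in the proof of Lemma~\ref{lem:descent}. Let $e\in kP$ and $e_0\in kP_0$ be the idempotents of $\psi_\xi$.

The group $\langle\sigma\rangle$ fixes $\psi_\xi$ and acts freely on $P\smallsetminus P_0$. In particular $|P|\equiv|P_0|$ modulo $\ell$. It follows that
\[
e=e_0+\sum_{i=0}^{\ell-1}t^iat^{-i}
\]
for some $a\in kP$. The last sum maps $V^t$ into $(1+t+\dots+t^{\ell-1})V$. So $e$ and $e_0$ act in the same way on $\widehat H^0(V)$. As $e_0S\neq0$ we get $eV\neq0$, and $\xi\in\WF(V)$ by \eqref{eq:wf}.
\end{proof}

\begin{lem}\label{lem:tate-length}
The $k\bH^F$-module $\widehat H^0(V)$ has length $O(1)$.
\end{lem}

\begin{proof}
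For a bounded complex $A$ of finite dimensional $k\langle\sigma\rangle$-modules, put $\hat h(A)=\dim\widehat H^0(A)+\dim\widehat H^1(A)$. This is invariant under shifts and subadditive on triangles. It vanishes on perfect complexes, and $\hat h(A)\leqslant2\sum_i\dim H^i(A)$. For a perfect complex $C$ of $k\bH^F$-modules, set
\[
\nu(C)=\hat h(C\otimes^L_{k\bH^F}V),
\]
where $\sigma$ acts through $V$. If $P$ is projective then $P\otimes_{k\bH^F}-$ is exact, so it commutes with $\widehat H^i$. Hence the sum of $\nu(P)$ over the projective indecomposable modules is the sum of the lengths of $\widehat H^0(V)$ and $\widehat H^1(V)$. By Corollary~\ref{cor:pim}, it suffices to bound $\nu$ on the cohomology complexes of the varieties $Y(w)$ of $\bH$.

Up to a shift, each such complex is $\RG_c(Z_0)$, where
\[
Z_0=\{x\in\bH\mid x^{-1}F(x)\in\mathbf N_0\}.
\]
Here $\mathbf N_0$ is the unipotent radical of a Borel subgroup of $\bH$ containing an $F$-stable maximal torus \cite[\S1]{DL}. Extend this to a Borel subgroup of $\bG$, with unipotent radical $\mathbf N$, and put $Z=\{x\in\bG\mid x^{-1}F(x)\in\mathbf N\}$. Then $\RG_c(Z)$ is a shift of $\RG_c(Y(v))$ for some $v\in W$.

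The group $\bG^F\rtimes\langle\sigma\rangle$ acts on $Z$ and on $V$. The quotient $\bG^F\backslash Z$ is $\mathbf N$, on which $\sigma$ has fixed point set $\mathbf N_0$. By Lang's theorem in $\bH$, the preimage of $\mathbf N_0$ in $Z$ is $Z'=\bG^F\times^{\bH^F}Z_0$. As $\sigma$ acts trivially on $Z_0$, we have an isomorphism of complexes of $k\langle\sigma\rangle$-modules
\[
\RG_c(Z')\otimes^L_{k\bG^F}V\cong\RG_c(Z_0)\otimes^L_{k\bH^F}V.
\]
The group $\bG^F\rtimes\langle\sigma\rangle$ acts freely on $Z\smallsetminus Z'$. So $\RG_c(Z\smallsetminus Z')\otimes^L_{k\bG^F}V$ is perfect over $k\langle\sigma\rangle$. It follows that
\[
\nu(\RG_c(Z_0))=\hat h\bigl(\RG_c(Z)\otimes^L_{k\bG^F}V\bigr)\leqslant2\,b(Y(v),V),
\]
which is $O(1)$ by Corollary~\ref{cor:mult}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}(b)]
By Lemma~\ref{lem:tate-length}, the module $\widehat H^0(V)$ has $O(1)$ composition factors. By Lemma~\ref{lem:tate-wf} and Remark~\ref{rem:H}, each has dimension $O(q^{\delta/2})$.
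\end{proof}

\section{Groups of Type $A$}\label{sec:typeA}

Theorem~\ref{thm:typeA} follows from Theorem~\ref{thm:main}, Corollary~\ref{cor:eigen}, and the next lemma.

\begin{lem}
If $n\geqslant3$ and $g\in\GL_n(\overline{\mathbb F}_p)$ is not scalar, then $\alpha_{\GL_n}(g)\leqslant(n-2)/(n-1)$.
\end{lem}

\begin{proof}
Using $u\mapsto u-1$ we work with nilpotent orbits $\cO$. For a set $Z$ of matrices, write $Z(x)$ for the subset commuting with the matrix $x$. As $\overline{\cO}$ is a cone, $\dim\overline{\cO}(x)$ is upper semicontinuous in $x$. It is also invariant under conjugating and scaling $x$.

Conjugate $g$ so that its $(1,n)$ entry is non-zero. Then conjugate by $\mathrm{diag}(z^{-1},1,\dots,1,z)$, multiply by $z^2$, and let $z\to0$. The limit is a nilpotent matrix $e$ of rank one, so $\dim\cO(g)\leqslant\dim\overline{\cO}(e)$. It therefore suffices to prove, for every non-zero orbit $\cO$, that the codimension $\gamma$ of $\cO(e)$ in $\cO$ satisfies $(n-1)\gamma\geqslant\dim\cO$.

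Let $\xi\in\cO$ have rank $j$. The partition dual to its Jordan type has first part $n-j$, so
\[
\dim\cO\leqslant n^2-(n-j)^2-j=j(2n-j-1).
\]
Let $\cO_e$ be the orbit of $e$. Counting commuting pairs in $\cO\times\cO_e$ gives $\gamma=2n-2-\dim\cO_e(\xi)$. The set $\cO_e(\xi)$ consists of the non-zero tensors $v\otimes\phi$ with $\xi v=0$, $\phi\xi=0$ and $\phi(v)=0$.

If $\ker\xi\not\subseteq\operatorname{im}\xi$ then the last equation is not implied by the others. So $\gamma\geqslant2j$, which suffices. Otherwise $\gamma=2j-1$ and $n\leqslant2j$. The inequality $j(2n-j-1)\leqslant(n-1)(2j-1)$ is equivalent to $n\leqslant j^2-j+1$. This holds unless $(n,j)=(4,2)$. In that case $\dim\cO=8$ and $(n-1)\gamma=9$.
\end{proof}

\section{Extensions Between Simple Modules}\label{sec:ext}

\begin{pa}
In this section $\bG$ and $p$ are again arbitrary, and implied constants may depend on the rank $n$. If $q=O(1)$ then $|\bG^F|=O(1)$, and Theorem~\ref{thm:ext} follows from the bar resolution. So assume $q$ is large. A character $\theta:T_{\bw}\to k^\times$ defines a $\bG^F$-equivariant local system $\cL_\theta$ of rank one on $X(\bw)$.
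\end{pa}

\begin{lem}\label{lem:length}
For all $w\in W$ and all $\theta$, the module $\bigoplus_iH^i_c(X(w),\cL_\theta)$ has length $O(1)$.\end{lem}

\begin{proof}
We repeat the argument of Section~\ref{sec:mult}, and may again assume $[\bG,\bG]$ is simply connected. For a word $\bw$ with $m$ letters, let $\Lambda(\bw)$ be the maximum over $\theta$ of the total length of $H_c^*(X(\bw),\cL_\theta)$. We bound $\Lambda(\bw)$ by induction on $m$. Call a local system on $X(\bw)$ \emph{toric} if it is attached to a $kT_{\bw}$-module. Such a local system is an iterated extension of sheaves $\cL_\theta$.

Assume first that $\bw$ is reduced. The sheaf $\cL_\theta$ is the pull-back under $\bar c$ of an $\bS$-equivariant Kummer sheaf on $\Gm^m$. Take the derived direct image of this Kummer sheaf to $\Af^m$. Its cohomology sheaves on $\Omega_I$ correspond to representations of $\bS_I/\bS_I^\circ$, of total dimension at most $2^{|I|}$. Their pull-backs to $X(\bw_I)$ are toric, because the $\bS_I$-torsor $Y_I$ is induced from $Y(\bw_I)$.

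By smooth base change and the affineness of $X(\bw)$, the groups $H^i_c(X(\bw),\cL_\theta)$ with $i\ne m$ therefore have total length at most $\sum_{I\ne\emptyset}2^{|I|}\Lambda(\bw_I)$. The alternating sum of all the cohomology groups is the reduction of a Deligne--Lusztig character. So the alternating sum of their lengths is $O(1)$, by Corollary~\ref{cor:mult}(b). This bounds $\Lambda(\bw)$.

If $\bw$ is not reduced, we use the partition of $Y(\bw)$ in the proof of Lemma~\ref{lem:words}. The closed piece contributes at most $\Lambda(\bw'')$. The open piece is the $\bS'$-torsor over $X(\bw')$ induced from $Y(\bw')$. On it, $T_{\bw}$ acts as the kernel of $\epsilon_i':\bS'\to\Gm$. The higher direct images with compact supports of $\cL_\theta$ on $X(\bw')$ are therefore toric, of total rank at most $2$. Hence $\Lambda(\bw)\leqslant\Lambda(\bw'')+2\Lambda(\bw')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
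Let $E_j$ be the maximum of $\dim\Ext^i(V,V')$ over all simple $V,V'$ and all $i\leqslant j$. Then $E_0=1$, and it suffices to show that $E_j=O(2^j+E_{j-1})$.

Given $V$, choose $w$ of minimal length $m$ with $b(Y(w),V)\ne0$. Let $C=\RG(Y(w))[m]$. This is a complex of $(k\bG^F,kT_w)$-bimodules, perfect on each side, with cohomology in degrees $\leqslant0$. By Poincar\'e duality we have
\[
\dim\Hom_{k\bG^F}(C,V'[i])=h^{m+i}(Y(w),V').
\]
By Proposition~\ref{prop:offmiddle} this vanishes for $i<0$, and it is non-zero when $V'=V$ and $i=0$.

Choose a character $\theta$ in the socle of the $kT_w$-module $\Hom_{k\bG^F}(C,V)$, and put $M=C\otimes^L_{kT_w}\theta$. Then $M$ has cohomology in degrees $\leqslant0$, and there is a morphism $M\to V$ which is surjective on $H^0$. By Lemma~\ref{lem:length} and duality, the cohomology of $M$ has total length $O(1)$. We thus get a triangle $M'\to M\to V$, in which $M'$ has cohomology in degrees $\leqslant0$ of total length $O(1)$. It follows that
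\[
\dim\Ext^j(V,V')\leqslant\dim\Hom(M,V'[j])+O(E_{j-1}).
\]

By adjunction,
\[
\Hom(M,V'[j])=\Hom_{kT_w}\bigl(\theta,R\!\Hom_{k\bG^F}(C,V')[j]\bigr).
\]
The complex $R\!\Hom_{k\bG^F}(C,V')$ has cohomology in degrees $\geqslant0$, of total dimension $O(1)$ by Corollary~\ref{cor:mult}(a). The abelian group $T_w$ is generated by $n$ elements, so $\Ext^i$ between any two of its characters has dimension at most $2^{n+i}$. Hence $\dim\Hom(M,V'[j])=O(2^j)$, as required.
\end{proof}

\end{document}
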